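\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newcommand{\saw}[1]{(\!(#1)\!)}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\sgn}{sgn}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{Unknotting Arcs of Alternating Links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every crossing change which unknots an alternating knot, in whatever diagram it is made, is isotopic to a crossing change in a reduced alternating diagram. More generally, we classify the rational tangle replacements of distance at least two that turn an alternating link into the unknot. This determines all knots in $S^3$ whose non-integral alternating surgeries arise from the Montesinos trick. The proof combines the changemaker theorem with a new inequality for the intersection of a Seifert surface with a definite spanning surface.
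\end{abstract}

\maketitle

\section{Introduction}
\label{introduction}

Suppose that the double branched cover of an alternating link $L$ is $p/q$-surgery on a knot $K\subset S^3$. The changemaker theorem, proved by Greene for $q\leq 2$ \cite{GreeneBraid,GreeneGenus} and extended to all $q$ by Gibbons \cite{Gibbons}, then puts a Goeritz lattice of $L$ into a very restricted form. From this form McCoy deduced two results \cite{McCoyUnknot,McCoyNonint}:
\begin{enumerate}
\item an alternating knot with unknotting number one has an unknotting crossing in every alternating diagram; and
\item if $q\geq2$, the same manifold is $p/q$-surgery on some knot in the class $\mathcal{D}$, which consists of the lifts of the dealternating crossing arcs in almost alternating diagrams of the unknot.
\end{enumerate}
These results produce a crossing and a knot. They do not identify the crossing change or the knot with which one began, and the difference is the same as that between the lens space realisation problem \cite{GreeneLens} and the Berge conjecture. Greene suggested that the knot given by an unknotting of an alternating knot might always come from a crossing in an alternating diagram \cite[Section 7.3]{GreeneBraid}. Baker, Kegel and McCoy conjecture that every knot with a non-integral alternating surgery lies in $\mathcal{D}$ \cite{BKM}.

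Here we confirm Greene's suggestion, and we prove the conjecture for every surgery that covers a tangle replacement on $L$. Let $B$ be a ball meeting $L$ in a rational tangle. Then $B$ is a regular neighbourhood of an arc $\alpha$ joining the two strands, which we call its \emph{core} and consider up to isotopy of $(S^3,L)$. Let $T$ be the tangle outside $B$. Suppose that some other rational tangle in $B$ closes $T$ up to the unknot. The double branched cover of $T$ is then the exterior of a knot $K\subset S^3$, and that of $L$ is $S^3_{p/q}(K)$. The integer $q\geq1$ is the \emph{distance} of the replacement. A crossing change has distance two, and its core is the vertical \emph{crossing arc} between the two strands.

\begin{thm}
\label{arc}
Let $L$ be a non-trivial alternating link, and suppose that a rational tangle replacement of distance $q\geq2$ turns $L$ into the unknot. Then its core is isotopic to a crossing arc in a reduced alternating diagram of $L$.
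\end{thm}

The replacement itself can be described as well.

\begin{thm}
\label{tangle}
Under the same hypotheses, $T$ is the complement of the dealternating crossing in an almost alternating diagram of the unknot. The replacing tangle is that crossing, and $L$ is recovered by substituting a rational tangle which makes the diagram alternating. In particular $K\in\mathcal{D}$, and every slope in $[n,n+1]$, where $n=\lfloor p/q\rfloor$, is an alternating surgery slope for $K$.
\end{thm}

\begin{cor}
\label{crossing}
Suppose that changing a crossing in an arbitrary diagram of a non-trivial alternating knot $L$ gives the unknot. Then this crossing change is isotopic to one in a reduced alternating diagram of $L$. In particular, both smoothings of the crossing are alternating links.
\end{cor}

Thus one finds all the ways of unknotting $L$ in one step by inspecting its finitely many reduced alternating diagrams. Unknotting crossing changes had been classified for two-bridge knots by means of the cyclic surgery theorem \cite{CGLS,KM}, for large algebraic knots by Gordon and Luecke \cite{GLConway}, and for knots of genus one by Coward and Lackenby \cite{CL}. It was also known that $K\in\mathcal{D}$ once $q$ exceeds a constant depending on $K$ \cite{BKM}. Both theorems fail when $q=1$, as we explain in Section \ref{remark}.

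The main step is to move $\alpha$ off a definite spanning surface $S$ of each sign. For minimal genus Seifert surfaces, results of this kind are due to Scharlemann and Thompson \cite{ST} and Kobayashi \cite{Kobayashi}, but their methods need an orientation. We instead intersect $S$ with the image of a Seifert surface for $K$, and use Scharlemann cycles \cite{Scharlemann,CGLS} to simplify $S$. As in Baker's work on knots in lens spaces \cite{Baker}, the small genus of $K$ makes bigons and trigons decisive. Some cycles at the ends of $\alpha$ cannot be removed without destroying definiteness, and the new ingredient is an inequality that controls them (Proposition \ref{energy}). Once $\alpha$ misses both surfaces, the ideas of Greene \cite{GreeneDef} and Howie \cite{Howie} place it above an alternating diagram, and the changemaker theorem locates its endpoints.

\section{An application of the changemaker theorem}
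\label{lattice}

We keep the notation above, with $q\geq2$. Let $Y$ be the double branched cover of $L$, and let $K^*\subset Y$ be the preimage of $\alpha$. This is the core of the surgery solid torus, so it generates $H_1(Y)$.

If $K$ is trivial then $T$ is rational, $\partial B$ is a bridge sphere for the two-bridge link $L$, and our statements can be read off the standard four-plat diagram. We therefore assume that $K$ has genus $g\geq1$, and take a mirror image if necessary so that $p>0$. Since $\det L=p\neq0$, the link $L$ is non-split and $Y$ is an $L$-space \cite{OSBranched}. Hence $p/q\geq 2g-1$ by \cite{OSRat}, and as $p/q$ is not an integer,
\begin{equation}
\label{genus}
2g-1<p/q.
\end{equation}
In particular $p>2$. Moreover $Y$ is irreducible, because the surgery is not integral \cite{GLReducible}.

Call a connected diagram \emph{prime} if it has a crossing, has no monogon region, and no circle meeting it in two points has crossings on both sides. Such a diagram is reduced. Let $D$ be a prime alternating diagram of $L$. The double cover $X$ of $B^4$ branched over a suitable checkerboard surface of $D$ is a sharp, negative-definite filling of $Y$ \cite{OSBranched}. If $V$ is the set of regions of the other colour, then $H_2(X)$, with the sign of its form reversed, is the lattice
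$$\Lambda=\Z^V/(1,\dots,1),\qquad |v|^2=\sum (v_u-v_w)^2.$$
The sum has one term for each crossing, $u,w\in V$ being the regions which meet there. In $H_1(Y)=\Lambda^*/\Lambda$, the lift of the crossing arc is represented up to sign by the functional $v\mapsto v_u-v_w$.

Let $W$ be the trace of the integral surgery given by the continued fraction $p/q=[a_0,\dots,a_l]$, where $l\geq1$ and $a_i\geq2$ for $i\geq1$. Let $w_0,\dots,w_l$ be the classes of its handles. We use the following part of \cite[Theorem 1.2]{Gibbons}. The hypothesis on correction terms made there was removed by McCoy \cite{McCoyNonint}; see \cite[Theorem 2.1]{McCoyThesis}.

\begin{prop}[Greene, Gibbons, McCoy]
\label{CM}
The lattice $H_2(X\cup-W)$, with the sign of its form reversed, has an orthonormal basis with the following properties.
\begin{enumerate}
\item There are basis vectors $e_0,f_1,\dots,f_r$ with $w_0=e_0+\sum\sigma_jf_j$, where the $\sigma_j$ are positive and each $\sigma_i-1$ is the sum of a subfamily of $\sigma_1,\dots,\sigma_{i-1}$.
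\item The vectors $w_1,\dots,w_l$ have coefficients $0,\pm1$ and do not involve the $f_j$. Each basis vector occurs among them at most once with each sign.
\item Some basis vector $e_*\neq e_0$ occurs in $w_l$ and in no other $w_i$.
\end{enumerate}
The lattice $\Lambda$ is the orthogonal complement of $w_0,\dots,w_l$.
\end{prop}

The next lemma is essentially McCoy's existence of a marked crossing \cite{McCoyUnknot,McCoyNonint}. We include a proof of the form that we need.

\begin{lem}
\label{class}
Up to sign, $K^*$ is homologous to the lift of a crossing arc of $D$.
\end{lem}
\begin{proof}
The knot $K^*$ bounds the cocore of the last handle of $W$. By (3), its class is therefore represented up to sign by the functional $\xi(v)=v\cdot e_*$ on $\Lambda$.

We claim that $|\xi(v)|\leq1$ whenever $v$ has least norm in $v+2\Lambda$. Suppose that $|\xi(v)|\geq2$. It suffices to find $z\in\Lambda$ with $z\cdot(v-z)>0$, for then $v-2z$ is shorter than $v$. Let $y$ be the projection of $v$ to the coordinates used by $w_1,\dots,w_l$. By (2), the equations $y\cdot w_i=0$ for $i\geq 1$ say that $y$ is an integral circulation on a directed graph. Thus $y$ is a sum of cycles, which are solutions with entries $0,\pm1$ whose signs agree with those of $y$. At least two of them, $z_1$ and $z_2$, involve $e_*$. If one of these does not involve $e_0$, it lies in $\Lambda$ and serves as $z$.

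Otherwise $z_1\cdot(y-z_1)\geq2$, and after changing the sign of $v$ we have $z_1\cdot e_0=1$ and $v\cdot e_0>0$. Since $v\cdot w_0=0$, there is a least $i$ with $v\cdot f_i\leq0$. Write $\sigma_i-1=\sum_{j\in J}\sigma_j$ with every $j\in J$ less than $i$, and set $z=z_1-f_i+\sum_{j\in J}f_j$. Then $z\in\Lambda$, and
$$z\cdot(v-z)=z_1\cdot(y-z_1)+(-v\cdot f_i-1)+\sum_{j\in J}(v\cdot f_j-1)\geq1.$$
This proves the claim.

A vector whose differences across all crossings are $0$ or $\pm1$ has least norm in its class modulo $2\Lambda$. Hence $|\xi(1_A)|\leq1$ for every $A\subset V$. As $\xi\neq0$ and $\xi(1_V)=0$, it follows that $\xi(v)=v_u-v_w$ for two regions $u,w$. These meet at a crossing, since otherwise the claim would fail for $v=1_u-1_w$.
\end{proof}

The two checkerboard surfaces of $D$ cut the exterior of $L$ into an upper and a lower ball. The upper ball meets $L$ along the overarcs of $D$. Each overarc passes over exactly one crossing, and we give the overarc and the crossing the same name.

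\begin{prop}
\label{overpass}
If $\alpha$ lies in one of these two balls, then it is isotopic to a crossing arc of $D$ or of a diagram obtained from $D$ by one flype.
\end{prop}
\begin{proof}
We may turn $D$ over so that $\alpha$ lies in the upper ball, where it joins overarcs $x$ and $x'$. It is unknotted in this ball. Otherwise $K^*$ would have a local knot, and since $Y\neq S^3$ the exterior of $K$ would contain an essential annulus of slope $p/q$. Such annuli have meridional or integral slope. Thus $x$ and $x'$ determine $\alpha$ up to isotopy.

Direct each edge of $D$ from the end where it passes under to the end where it passes over. An edge $y\to y'$ is then part of the overarc $y'$, and the unknotted arc from the overarc $y$ to the overarc $y'$ is isotopic to the crossing arc at $y$. The boundary of each region is a directed cycle. A non-empty proper set of crossings has as many incoming as outgoing edges, and it has at least two of each because $D$ is prime.

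By the Wirtinger presentation, $H_1(Y)$ is the group of integral combinations of overarcs with coefficient sum zero, modulo the relations $r_y=\sum_{y\to z}(y-z)$. In this group $[K^*]=\pm(x-x')$, so $x\neq x'$. By Lemma \ref{class}, after possibly exchanging $x$ and $x'$, there are an edge $y\to y'$ and an integral function $\phi$ on the crossings such that
\begin{equation}
\label{laplace}
\sum_z\phi(z)r_z=(x+y')-(x'+y).
\end{equation}
The coefficient of a crossing $z'$ on the left is $\sum_{z\to z'}(\phi(z')-\phi(z))$. If $\phi$ is constant, then $x=y$ and $x'=y'$, and we are done.

Otherwise let $A$ and $A'$ be the sets on which $\phi$ is maximal and minimal. Sum the coefficients of \eqref{laplace} over $A$. Each incoming edge contributes at least one on the left, while the right gives at most two. Hence $A$ has exactly two incoming edges, their heads are $x$ and $y'$, and $\phi$ rises by one along each. In the same way $A'$ has exactly two incoming edges, with heads $x'$ and $y$. The edge $y\to y'$ goes from $A'$ to $A$, so $\phi$ takes only two values and $A'$ is the complement of $A$.

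These four edges are therefore met by a circle $C$ separating $A$ from $A'$, and their directions alternate along $C$. So one of the four arcs of $C-D$ joins the edges with heads $x$ and $x'$, and is isotopic to $\alpha$. The opposite arc joins the edge $y\to y'$ to an edge with head $y$. As $D$ is reduced, it cuts off a corner of a region at $y$. Thus the tangle on the $A'$ side of $C$ is the sum of the crossing $y$ and another tangle. Flype $y$ across that tangle. This leaves $C$ fixed, and $\alpha$ now cuts off a corner at the new crossing, so it is isotopic to its crossing arc.
\end{proof}

\section{Preliminaries on spanning surfaces}
\label{surfaces}

It remains to put $\alpha$ in the position required by Proposition \ref{overpass}. This section reduces the task to one about a single surface, and develops the tools for it. The sign of the surgery plays no part here.

\subsection{Definite Surfaces}

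A \emph{spanning surface} is a compact surface $S\subset S^3$ with boundary $L$ and no closed components. We write $G_S$ for its Gordon--Litherland form on $H_1(S)$, and call $S$ \emph{definite} if $G_S$ is. Two facts from \cite{GLi} will be used. If $S$ is connected, then $|\det G_S|=\det L$. Also, the signature of $G_S$ minus half the sum of the framings which $S$ induces on the components of $L$ is independent of $S$. The checkerboard surfaces of an alternating diagram are definite, one of each sign.

\begin{lem}
\label{definite}
Every spanning surface for $L$ is connected. If $S$ is definite, and $S'$ induces the same framings and has $\chi(S')\geq\chi(S)$, then $\chi(S')=\chi(S)$ and $S'$ is definite of the same sign.
\end{lem}
\begin{proof}
Given a disconnected spanning surface, connect it using as few tubes as possible. The meridian of a tube is a non-zero element of the radical of the resulting form, contrary to $\det L\neq0$. For the second statement, $G_{S'}$ has the same signature as $G_S$ and no larger rank.
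\end{proof}

Cutting $S^3$ along $S$ gives a manifold $H$ whose boundary $\Sigma$ maps two-to-one onto $S$, folding along $L$. Let $\tau$ be the involution of $\Sigma$ exchanging the sheets. The manifold $Y$ consists of two copies of $H$ glued by $\tau$.

Suppose that $z\in H_1(\Sigma;\mathbb{Q})$ bounds in $H$, and let $\bar z$ be its image in $S$. By definition, $G_S(\bar z,\bar z)$ is the linking number of $\bar z$ with $z+\tau z$ pushed into $H$. The first summand contributes nothing, since it bounds in the complement of $S$. The second can be intersected with a 2-chain in $H$ bounded by $z$. Fixing once and for all the appropriate rule for orienting $\partial H$, we obtain
\begin{equation}
\label{GL}
G_S(\bar z,\bar z)=z\cdot\tau z.
\end{equation}

The next proposition adapts the argument of \cite{GreeneDef,Howie} to the complement of $\alpha$. The restriction on arcs of intersection in its proof is also found in work of Kindred \cite{Kindred}.

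\begin{prop}
\label{both}
Suppose that $L$ has a positive-definite and a negative-definite spanning surface, each meeting $\alpha$ only in its endpoints. Then $L$ has a prime alternating diagram for which $\alpha$ lies in the upper or the lower ball.
\end{prop}
\begin{proof}
Work in the exterior $N$ of $L$. Among transverse pairs $S_+,S_-\subset N$ of such surfaces, choose one whose intersection has the fewest components.

There are no circles of intersection. Indeed, a circle $\gamma$ receives the same framing from both surfaces, so it has square zero in both forms and is null-homologous in both surfaces. It thus bounds orientable subsurfaces of $S_+$ and $S_-$. These are Seifert surfaces for $\gamma$ which are definite of opposite signs, so both are discs. Exchanging discs at an innermost circle would reduce the intersection without meeting $\alpha$.

No arc of intersection cuts a half-disc off either surface. If one did, say off $S_+$, we could boundary-compress $S_-$ along an outermost such half-disc, again reducing the intersection without meeting $\alpha$. If this creates no trivial circle on $\partial N$, the result is a spanning surface isotopic in $S^3$ to $S_-$ cut along an arc, and so is definite. If it creates a trivial circle, cap the circle off. The Euler characteristic has risen by two, so by Lemma \ref{definite} the cap lies in a closed component, and discarding that component leaves a definite surface.

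Next let $b$ be an arc of intersection and $\tilde b\subset Y$ its preimage. The preimages of $S_\pm$ give $\tilde b$ two framings. In the double cover of $B^4$ branched over $S_\pm$, the knot $\tilde b$ bounds a disc over which the corresponding framing extends, and which represents the class $b^*\in H^1(S_\pm)$ dual to $b$. Up to a universal sign, the rational self-linking numbers of $\tilde b$ in the two framings are therefore
$$G_{S_+}^{-1}(b^*,b^*)\geq0\qquad\text{and}\qquad G_{S_-}^{-1}(b^*,b^*)\leq0.$$
On the other hand, the preimages of $S_\pm$ are transverse along $\tilde b$ except over the two endpoints of $b$. Each endpoint contributes a half-turn to the difference of framings, in the direction given by its sign as a point of $\partial S_+\cap\partial S_-$. Hence, with a suitable sign convention, every arc either has two positive endpoints, or has endpoints of opposite signs and separates both surfaces. Let there be $k$ arcs of the first kind and $k_0$ of the second. The signature formula gives $k=b_1(S_+)+b_1(S_-)$.

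Along an arc of the second kind the two framings agree, so we may cut both surfaces along it, performing the same band move on their common boundary. Doing so for all $k_0$ arcs gives surfaces $S'_\pm$, each with $k_0+1$ components, which meet only in arcs of the first kind. As in \cite{GreeneDef,Howie}, they are the checkerboard surfaces of an alternating diagram on a closed surface $\Pi$, and $S'_+\cup S'_-$ is a spine of a neighbourhood of $\Pi$. Now
$$\chi(\Pi)=\chi(S'_+)+\chi(S'_-)+k=2(k_0+1),$$
and $\Pi$ has at most $k_0+1$ components. So it consists of $k_0+1$ spheres, each carrying a connected diagram. The $k_0$ bands join these in the pattern of a tree.

A connected alternating diagram with determinant one and at least one crossing has at least two monogon regions. Suppose that $k_0>0$. Since there are no half-discs, the diagram at a leaf of the tree has a crossing and at most one monogon, so its determinant exceeds one. Its sphere, pushed towards the band, splits that diagram off $L$ as a connected summand. There are at least two leaves, which contradicts the irreducibility of $Y$.

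Thus $k_0=0$, and $S_\pm$ are the checkerboard surfaces of a connected alternating diagram of $L$ without monogons. A circle meeting it in two points, with crossings on both sides, would again give two summands of determinant greater than one. So the diagram is prime.
\end{proof}

\subsection{A Graph on the Seifert Surface}

By a theorem of Hirasawa, Hiura and Sakuma \cite{HHS}, the exterior of a strongly invertible knot contains a minimal genus Seifert surface which is disjoint from its image under the inversion. Apply this to $K$ and project. We obtain an orientable surface $F$, properly embedded in the exterior of $B$ and disjoint from $L$, with $\chi(F)=1-2g$.

Choose a positive-definite spanning surface $S$ which meets the interior of $\alpha$ transversely in the least possible number $t$ of points. These points divide $\alpha$ into consecutive subarcs $\alpha_0,\dots,\alpha_t$. We may assume that $S\cap B$ consists of $t$ meridian discs, together with one half-disc at each end joining a strand of $L$ to $\partial B$. Take coordinates
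$$\partial B=(\mathbb{R}/\Z\times[0,t+1])/\!\sim,\qquad(\theta,0)\sim(-\theta,0),\quad(\theta,t+1)\sim(c-\theta,t+1),$$
in which $S\cap\partial B$ is the set of points of integral height. We choose them so that $\partial F$ is the union of the $2p$ vertical segments whose \emph{angles} $\theta$ are the odd multiples of $1/4p$. Here $0<c<1$, and comparing the slopes $0$ and $p/q$ shows that $pc$ is an integer with $q\cdot pc\equiv\pm1\pmod p$. Angles are represented in $(-\frac12,\frac12)$.

Make $F$ transverse to $S$, with as few circles of intersection as possible. By Lemma \ref{definite} and an innermost disc argument, none of these circles bounds a disc in $F$. We call the arcs of $F\cap S$ \emph{edges}, and the pieces into which $S$ cuts $F$ \emph{faces}. There are $p$ endpoints of edges at each of the \emph{extreme} heights $0$ and $t+1$.

A segment $\{\theta\}\times[i,i+1]$ of $\partial F$ is a \emph{corner on} $\alpha_i$, and has a bottom and a top. A disc face with two or three corners is a \emph{bigon} or a \emph{trigon}. Each edge has two \emph{sides}, and each side joins two ends of corners of a face. We call a side \emph{level} if it joins two tops or two bottoms.

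\begin{lem}[Parity rule]
\label{parity}
A side joining a corner on $\alpha_i$ to a corner on $\alpha_j$ is level if and only if $i-j$ is odd.
\end{lem}
\begin{proof}
Orient $F$. Give a corner on $\alpha_i$ the sign $(-1)^i$ if $\partial F$ runs up it, and the opposite sign if $\partial F$ runs down it. These signs alternate along $\partial F$. Lift $F$ to $Y$. Successive corners also lie alternately in the two copies of $H$, so all corners of a face have the same sign. A side is level exactly when its two corners run in opposite directions.
\end{proof}

A side which is not level joins a top at some height $u$ to a bottom at some height $w$, and $u\neq w$ by the parity rule. We call it \emph{inner} if $u>w$ and \emph{outer} if $u<w$. The parity rule also forbids an edge with both endpoints at the same extreme height. There are therefore three types of edge:
\begin{enumerate}
\item with no extreme endpoint, having either two level sides or one inner and one outer side;
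\item with one extreme endpoint, having one inner and one level side; and
\item with two extreme endpoints, having two inner sides.
\end{enumerate}

\begin{defn}
A \emph{cycle} is a disc face all of whose sides are inner. The faces across its edges are its \emph{neighbours}.
\end{defn}

Crossing an inner side from a top to a bottom never increases the index $i$. So all corners of a cycle lie on a single $\alpha_i$, and cycles are the Scharlemann cycles of this setting. Every disc face with one corner is a cycle.

\subsection{Sawtooth Calculus}

Let $\saw{x}=x-\lfloor x\rfloor-\frac12$ for $x\notin\Z$, and $\saw{x}=0$ for $x\in\Z$. By a \emph{measure} we mean a rational combination of the point masses $\delta_\theta$ at our $2p$ angles. Define
$$\langle m,m'\rangle=\sum m(\theta)m'(\theta')\saw{\theta-\theta'},\qquad[m,m']=\sum m(\theta)m'(\theta')\saw{\theta+\theta'}.$$
The first pairing is skew and the second is symmetric. If $m$ has total mass zero, two rules make computation easy. First, $z\mapsto\langle m,\delta_z\rangle$ is a step function. It jumps by $m(\theta)$ as $z$ increases through $\theta$, and takes the mean of its two limits at $\theta$. Second,
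\begin{equation}
\label{square}
[m,m]=-\sum_{\theta>0>\theta'}\sgn(\theta+\theta')\,m(\theta)m(\theta').
\end{equation}

A rational combination $v$ of faces determines measures $m_0,\dots,m_t$, where $m_i(\theta)$ is the coefficient of the face containing the corner on $\alpha_i$ at angle $\theta$. We define its \emph{energy} by
$$E(v)=[m_0,m_0]-2\sum_{i=0}^{t-1}\langle m_i,m_{i+1}\rangle-\sum m_t(\theta)m_t(\theta')\saw{\theta+\theta'-c}.$$

\begin{prop}
\label{energy}
After reversing the coordinate $\theta$ if necessary, $E(v)\geq0$ for every $v$ such that $m_0,\dots,m_t$ have equal total mass.
\end{prop}
\begin{proof}
The sum of all faces gives the uniform measure on every $\alpha_i$, and this pairs to zero with every measure in each term of $E$. Subtracting a multiple of it, we may assume that each $m_i$ has mass zero.

Regard the faces as lying in $H$. By the proof of Lemma \ref{parity}, they can be oriented so that corners on $\alpha_i$ point up for even $i$ and down for odd $i$. Shrink $B$ to $\alpha$. The corners then cancel, and $\partial v$ becomes a 1-cycle $z$ in $\Sigma$ which bounds in $H$. By \eqref{GL} we have $z\cdot\tau z\geq0$.

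Both $z$ and $\tau z$ are carried by the preimage in $\Sigma$ of $F\cap S$. This is a graph with a vertex at each end of each $\alpha_i$, together with some disjoint circles which contribute nothing. The intersection number of two 1-cycles on a graph in an oriented surface is a sum over the vertices. A vertex contributes $\langle m,m'\rangle$, where $m$ and $m'$ are the two outflows, regarded as measures on a small oriented circle about it. (This is the usual local formula, obtained by averaging the two ways of pushing the second 1-cycle off each edge.)

Choose the direction of $\theta$ so that it orients this circle positively at the bottom of each $\alpha_i$, and hence negatively at the top. The outflow of $z$ is $-(-1)^im_i$ at the bottom of $\alpha_i$ and $(-1)^im_i$ at the top. The involution $\tau$ exchanges the top of $\alpha_i$ with the bottom of $\alpha_{i+1}$, preserving angles, so each of these two vertices contributes $-\langle m_i,m_{i+1}\rangle$. It acts at the two extreme vertices by $\theta\mapsto-\theta$ and $\theta\mapsto c-\theta$, and these contribute the first and last terms of $E(v)$. Thus $E(v)=z\cdot\tau z$.
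\end{proof}

We fix this direction of $\theta$. The whole set-up, including $c$ and $E$, is preserved by the two changes of coordinates
\begin{equation}
\label{symmetries}
(\theta,h)\mapsto(\theta+\tfrac12,h)\qquad\text{and}\qquad(\theta,h)\mapsto(\tfrac c2-\theta,t+1-h).
\end{equation}
The second exchanges the ends of $\alpha$. We use it to transfer all definitions and statements from $\alpha_0$ to $\alpha_t$.

\subsection{Removing Cycles}

From now on assume that $t\geq1$. Let $e$ be an edge of a cycle on $\alpha_0$. We say that $e$ has \emph{angles} $(\theta,\theta')$ if it joins the bottom of the corner of the cycle at $\theta$ to the top of the corner at $\theta'$. Its other side is level, and joins the bottom of the corner on $\alpha_0$ at $P=-\theta$ to the bottom of the corner on $\alpha_1$ at $Q=\theta'$. Set
$$s(e)=[\delta_\theta-\delta_{\theta'},\delta_\theta-\delta_{\theta'}]=\saw{2\theta}+\saw{2\theta'}-2\saw{\theta+\theta'}.$$
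This is zero if $\theta$ and $\theta'$ have the same sign, and is $\sgn(\theta+\theta')=\pm1$ otherwise.

\begin{defn}
The edge $e$ is \emph{bad} if $s(e)=1$.
\end{defn}

For a bad edge, the definition of $s(e)$ can be rewritten as
\begin{equation}
\label{badbottom}
\saw{2P}-2\saw{P-Q}=\saw{2Q}-1.
\end{equation}
Likewise, if the other side of a bad edge of a cycle on $\alpha_t$ joins corners at $P'$ on $\alpha_t$ and at $Q'$ on $\alpha_{t-1}$, then
\begin{equation}
\label{badtop}
-2\saw{Q'-P'}-\saw{2P'-c}=-\saw{2Q'-c}-1.
\end{equation}

\begin{lem}
\label{remove}
Every cycle lies on $\alpha_0$ or $\alpha_t$, and every cycle with at most three corners has a bad edge. In particular, no disc face has just one corner, and both edges of a bigon cycle are bad.
\end{lem}
\begin{proof}
Suppose that $\sigma$ is a cycle on $\alpha_i$ with $0<i<t$. Tube $S$ along $\alpha_i$. Then $\partial\sigma$ is an embedded curve on the new surface which always runs over the tube in the same direction, so it is not null-homologous. Compress along $\sigma$. No closed component appears, as it would be orientable and $\partial\sigma$ would then be null-homologous. By Lemma \ref{definite} the result is positive-definite, and it meets the interior of $\alpha$ in $t-2$ points. This is a contradiction.

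Now let $\sigma$ be a cycle on $\alpha_0$ with at most three corners and no bad edge. Any two of its corners are joined by an edge, so $|\theta|<|\theta'|$ whenever $\theta>0>\theta'$ are angles of its corners. Shrink $B$ to $\alpha$, and let $o\in L$ be the foot of $\alpha_0$. The edges of $\sigma$ arrive at $o$ in the order of $|\theta|$. The disc $\sigma$ lies on the front of $S$ along those with $\theta>0$, and on the back along the others.

Suppose first that all the angles have the same sign. Slide the foot of $\alpha_0$, carrying $\sigma$ with it, to a nearby interior point of $S$ on the corresponding side. We recover $\alpha$ up to isotopy by continuing through $S$ and returning to $L$ along the other side. This costs one intersection point. But $\sigma$ now lies on an interior subarc, so tubing and compressing removes two, contrary to the choice of $t$.

Suppose instead that both signs occur. By the ordering above, we can gather the front edges at one point and the back edges at another, on either side of $o$. Join these two points by the arc $\omega\subset\Sigma$ which passes round $L$ through $o$. The vertex formula in the proof of Proposition \ref{energy}, together with \eqref{square}, gives $\omega\cdot\tau\omega=-1$.

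Attach a small half-twisted band to $S$, with its feet on either side of $o$. This adds a kink to $L$ and a crosscap to $S$, giving a spanning surface $S'$. Let $\omega'$ be the arc with the same endpoints as $\omega$ which runs along one side of the band, from the front of $S$ to the back. Choose the sense of the twist so that $\omega'$ passes round the outside of the band, rather than through the hole which the band encloses. Then $\omega$ can be moved onto $\omega'$, carrying $\sigma$ and $\alpha_0$ with it. Since $\omega'$ projects to an embedded arc in the interior of $S'$, contracting it to a point puts the foot of $\alpha_0$ in the interior of $S'$. As before, we recover $\alpha$ at the cost of one intersection point and then remove two.

It remains to check that $S'$ is positive-definite. Let $\mu$ be the boundary of the disc spanning the hole, in the boundary of $S^3$ cut along $S'$. Then $H_1(S')$ is the orthogonal sum of $H_1(S)$ and $\Z\bar\mu$. Displace $\omega$ along $L$ so that it avoids the band. The loop $\omega'-\omega$ bounds near the band in the complement of $S'$, so it is homologous to a multiple $k\mu$. By \eqref{GL},
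$$0=\omega'\cdot\tau\omega'=\omega\cdot\tau\omega+k^2\mu\cdot\tau\mu=-1+k^2G_{S'}(\bar\mu,\bar\mu).$$
So the crosscap is positive, and we have again contradicted the choice of $t$.
\end{proof}

The cycles that survive cannot have neighbours which are too small.

\begin{lem}
\label{neighbours}
Let $t\geq2$, and let $\sigma$ be a cycle on $\alpha_0$ with two or three corners.
\begin{enumerate}
\item Some neighbour of $\sigma$ is not a bigon.
\item If $\sigma$ and one of its neighbours are bigons, then the other neighbour is not a trigon with all its corners on $\alpha_0$ and $\alpha_1$.
\end{enumerate}
\end{lem}
\begin{proof}
In each case we exhibit a combination of faces with negative energy, for which $m_0$ and $m_1$ have mass zero and the other $m_i$ vanish. For such a combination $E=[m_0,m_0]-2\langle m_0,m_1\rangle$.

(1) Index the edges $e_j$ of $\sigma$ cyclically, so that $e_j$ has angles $(\theta_j,\theta_{j+1})$ and $e_1$ is bad. Put $d_j=\delta_{\theta_j}-\delta_{\theta_{j+1}}$, so that $\sum d_j=0$ and $[d_j,d_j]=s(e_j)$. If each neighbour $f_j$ is a bigon, then
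$$E(f_1-f_2)=-[d_1,d_1]+2[d_1,d_2].$$
When $\sigma$ is a bigon this equals $-3$. When $\sigma$ is a trigon it equals $s(e_3)-s(e_2)-2$. Two of the three angles have the same sign, so one of $s(e_2)$ and $s(e_3)$ vanishes, and the energy is again negative.

(2) The corners of $\sigma$ are at $a$ and $-b$, where $0<b<a<\frac12$. One neighbour $f_1$ has corners at $-a$ on $\alpha_0$ and at $-b$ on $\alpha_1$. The other, $f_2$, has corners at $b$ on $\alpha_0$ and at $a$ on $\alpha_1$. The first symmetry in \eqref{symmetries} exchanges their roles, so we may suppose that $f_2$ is a bigon and that $f_1$ has one further corner, at angle $x$.

If this corner is on $\alpha_0$, put $u=\delta_x-\frac12(\delta_a+\delta_{-b})$. Then
$$E(f_1-f_2-\tfrac12\sigma)=-3+4\langle u,\delta_a-\delta_{-b}\rangle+[u,u].$$
The step function rule gives $\langle u,\delta_a-\delta_{-b}\rangle=\pm\frac12$, and \eqref{square} gives $[u,u]\leq\frac14$. So the energy is at most $-\frac34$.

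If the corner is on $\alpha_1$, take $f_1-2f_2+\frac12\sigma$, for which
$$m_0=\delta_{-a}+\tfrac12\delta_{-b}-2\delta_b+\tfrac12\delta_a,\qquad m_1=\delta_{-b}+\delta_x-2\delta_a.$$
By \eqref{square}, $[m_0,m_0]=-\frac94$. Up to a constant, $\langle m_0,\delta_z\rangle$ equals $1$, $\frac32$, $-\frac12$ on the intervals $(-a,-b)$, $(-b,b)$, $(b,a)$, and $0$ outside $[-a,a]$. Hence $\langle m_0,m_1\rangle\geq\frac54-\frac12+\frac12>0$, and the energy is negative.
\end{proof}

\section{Proofs of the main results}

The results of Section \ref{introduction} follow from one further proposition, which is proved in Sections \ref{long} and \ref{short}.

\begin{prop}
\label{disjoint}
With notation as above, $t=0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{arc}]
Proposition \ref{disjoint}, applied to $L$ and to its mirror image, gives the two surfaces needed in Proposition \ref{both}. Now apply Proposition \ref{overpass}.
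\end{proof}

\begin{proof}[Proof of Theorem \ref{tangle}]
Let $\mathcal{T}$ be an alternating diagram of $T$ in a disc. Its two crossingless closures have slopes $\delta,\delta'$, adjacent in the Farey graph, and determinants $d,d'$. The rational closures which keep the diagram alternating have slopes $x\delta+y\delta'$ with $x,y\geq0$, for suitable orientations of $\delta$ and $\delta'$. These slopes fill an interval $I(\mathcal{T})$, and counting spanning trees shows that the determinants are $xd+yd'$. So if $d,d'>0$, the slope $\infty$, which gives the unknot, is not in the interior of $I(\mathcal{T})$.

Deleting the crossing given by Theorem \ref{arc} leaves a diagram with $d,d'>0$ and $p/q=\delta+\delta'$. Neither $\delta$ nor $\delta'$ is $\infty$, since $q\geq2$. Hence $p/q\in I(\mathcal{T})\subset[n,n+1]$, where $n\geq1$ by \eqref{genus}. Among all alternating diagrams of $T$ with this property, choose $\mathcal{T}$ with the fewest crossings. If $I(\mathcal{T})=[n,n+1]$, then the slope $\infty=\delta-\delta'$ is realised by a single dealternating crossing, as required.

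Suppose not. The unknot then has a diagram $\mathcal{T}\cup\mathcal{R}$, where $\mathcal{R}$ is a reduced rational tangle diagram which alternates in the opposite sense and has at least two crossings. Choose the checkerboard colouring so that no crossing of $\mathcal{R}$ joins its two white boundary regions. Smooth the crossings so as to encircle the black regions of $\mathcal{T}$ and the white regions of $\mathcal{R}$. This is the all-$A$ or the all-$B$ state. One of its circles passes through all four endpoints, and the others surround interior regions.

By a theorem of Thistlethwaite \cite{Thistlethwaite} (see also \cite[Theorem 2.15]{Ozawa}), every crossing in a semi-adequate diagram of the unknot is nugatory. The crossings of $\mathcal{R}$ are not, so some crossing joins a state circle to itself. By our choice of colouring it lies in $\mathcal{T}$. It is not nugatory in $\mathcal{T}$, by minimality, so it joins the two black boundary regions. Flype it to the boundary of the disc and untwist it.

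This gives an alternating diagram $\mathcal{T}'$ of $T$ with fewer crossings and with $I(\mathcal{T}')\supset I(\mathcal{T})$. The new endpoint is $\delta-\delta'$, which lies in $[n,n+1]$ because $I(\mathcal{T})$ is a proper Farey subinterval. Both closures of $\mathcal{T}'$ thus have positive determinant, so $\infty\notin I(\mathcal{T}')$ and $I(\mathcal{T}')\subset[n,n+1]$. This contradicts the choice of $\mathcal{T}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{crossing}]
Here $p/q=n+\frac12$. By the proof above, this is the mediant of the slopes $\delta,\delta'\in[n,n+1]$ of the two smoothings of the crossing given by Theorem \ref{arc}. So these slopes are $n$ and $n+1$, and changing that crossing is the filling of slope $\infty$. The smoothings of the original crossing also have slopes $n$ and $n+1$, these being the only slopes adjacent to both $p/q$ and $\infty$.
\end{proof}

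\subsection{Proof of Proposition \ref{disjoint} when $t\geq2$}
\label{long}

Give each inner side weight $\frac14$, each level side weight $\frac12$, and each outer side weight $\frac34$. The two sides of an edge together weigh $1$, less $\frac14$ for each extreme endpoint. If there are $e$ edges, the total weight is therefore $e-p/2$. On the other hand, the Euler characteristics of the faces add up to $e+\chi(F)$. We will redistribute the weight so that every disc face has weight at least $1$ and every other face has non-negative weight. It will follow that $2g-1\geq p/2$, contrary to \eqref{genus}.

A disc face has an even number of level sides, and at least two sides in all. So the only disc faces of weight less than $1$ are the cycles with two or three corners. These collect what they lack from their neighbours as follows, which is possible by Lemma \ref{neighbours}(1).
\begin{enumerate}
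\item A trigon cycle takes $\frac14$ across one edge, from a neighbour which is not a bigon.
\item A bigon cycle with no bigon neighbour takes $\frac14$ across each edge.
\item A bigon cycle with a bigon neighbour takes $\frac12$ from its other neighbour.
\end{enumerate}
Every payment is made by a level side, so no side is left with negative weight. It remains to check that a disc face $f$ with at least one paying side keeps weight at least $1$. By construction $f$ has at least three sides.

Each paying side of $f$ has a \emph{target}, defined as follows. If it pays a cycle on $\alpha_0$, start along its corner on $\alpha_0$ and follow $\partial f$ to the first side which is not inner. All corners passed lie on $\alpha_0$, and the target meets the top of the last one. If it pays a cycle on $\alpha_t$, proceed symmetrically. A target has weight at least $\frac12$. It pays nothing, because a paying side which meets the top of a corner does so on $\alpha_{t-1}$ or $\alpha_t$, and $t\geq2$. So we are done if $f$ has two distinct targets. A side can be the target of at most two paying sides, which leaves two cases.

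Suppose that $f$ has one paying side, say for a cycle on $\alpha_0$. It has another level side. The non-paying sides therefore already weigh at least $1$, unless $f$ is a trigon whose third side is inner. In that case the inner side joins the top of a corner on $\alpha_0$ or $\alpha_1$ to the bottom of the third corner, so this corner also lies on $\alpha_0$ or $\alpha_1$. By Lemma \ref{neighbours}(2), the payment is only $\frac14$. As $f$ began with weight $\frac54$, it keeps weight $1$.

Suppose that $f$ has two paying sides with a common target. If they paid cycles at the same end of $\alpha$, the target would be a level side joining two corners on the same subarc, contrary to Lemma \ref{parity}. So the target joins the top of a corner on $\alpha_0$ to the bottom of a corner on $\alpha_t$, and is outer. If $f$ has a fourth side we are done. Otherwise $f$ is a trigon of weight $\frac74$, whose third corner lies on $\alpha_1=\alpha_{t-1}$, and so $t=2$. It keeps weight at least $1$ unless both payments are $\frac12$. In that event both edges belong to bigon cycles, and are bad. Let $P,Q,P'$ be the angles of the corners of $f$ on $\alpha_0,\alpha_1,\alpha_2$. By \eqref{badbottom} and \eqref{badtop},
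\begin{align*}
E(f)&=\saw{2P}-2\saw{P-Q}-2\saw{Q-P'}-\saw{2P'-c}\\
&=\saw{2Q}-\saw{2Q-c}-2<0,
\end{align*}
contrary to Proposition \ref{energy}. This rules out $t\geq2$.

\subsection{Proof of Proposition \ref{disjoint} when $t=1$}
\label{short}

By the parity rule, every edge now joins height $1$ to an extreme height. There are $2p$ edges, each with one inner and one level side. A bigon $f$ which is not a cycle has one corner on each of $\alpha_0$ and $\alpha_1$, say at $P$ and $Q$. Such a bigon cannot lie across a bad edge from a cycle. Indeed, if the cycle is on $\alpha_0$, then \eqref{badbottom} gives
$$E(f)=\saw{2Q}-\saw{2Q-c}-1<0,$$
and the other end is symmetric.

Suppose that $q\geq3$. Give inner sides weight $\frac13$ and level sides weight $\frac12$, and let each bigon cycle take $\frac16$ across each edge. Every side keeps weight at least $\frac13$, and no bigon pays, so every disc face ends with weight at least $1$. Hence $2p+\chi(F)\leq\frac56\cdot2p$. This says that $2g-1\geq p/3$, contrary to \eqref{genus}.

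Now suppose that $q=2$, so that $p$ is odd and $L$ is a prime knot. We have $p\geq11$. Otherwise $L$ has at most nine crossings, since the determinant of an alternating knot bounds its crossing number, and the tables show that a prime alternating knot of determinant at most nine is two-bridge. But then $K$ is a torus knot $T_{r,s}$ by \cite{CGLS}, and $p=2|rs|\pm1\geq11$ by \cite{Moser}. Since $pc=(p\pm1)/2$, we conclude that
\begin{equation}
\label{twist}
c\leq\tfrac6{11}.
\end{equation}

Return to the weights of Section \ref{long}. Each bigon cycle takes $\frac14$ across each edge, and each trigon cycle takes $\frac14$ across one bad edge, which we choose as follows. By \eqref{symmetries}, a bad edge can be normalised so that its cycle lies on $\alpha_0$ and its angles are $(a,-b)$, with $0<b<a<\frac12$. We require that the angle $x$ of the third corner does not lie in $(-a,-b)$. If it does, then the edge with angles $(x,a)$ is also bad. After normalising that edge the remaining corner has positive angle, so we choose that edge instead.

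Every side keeps weight at least $\frac14$, and no bigon pays. A trigon which is not a cycle begins with weight $\frac54$. We therefore reach the same contradiction as in Section \ref{long}, unless some trigon $f$ pays on both of its level sides.

One of these two sides joins bottoms and the other joins tops. By symmetry, suppose that $f$ has two corners on $\alpha_0$ and one on $\alpha_1$. Let $\sigma$ be the cycle on $\alpha_0$ which $f$ pays, let $k\in\{2,3\}$ be its number of corners, and normalise their common edge to have angles $(a,-b)$. The corners of $f$ are then at $-a$ and some $R$ on $\alpha_0$, and at $Q=-b$ on $\alpha_1$. The combination $v=f-\frac1k\sigma$ has
$$m_0=\delta_R+u,\qquad m_1=\delta_Q,\qquad u=\delta_{-a}-\tfrac1k\sum\delta_\theta,$$
where the sum is over the corners of $\sigma$. Both $m_0$ and $m_1$ have mass one. Put $h(z)=\langle u,\delta_z\rangle$. Applying \eqref{badtop} to the other paying side, we find that
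\begin{align*}
E(v)&=\saw{2R}+2h(-R)+[u,u]-2\saw{R-Q}-2h(Q)-\saw{2Q-c}\\
&=\saw{2R}-\saw{2R-c}-1+[u,u]+2\bigl(h(-R)-h(Q)\bigr).
\end{align*}

We bound these terms in turn. The difference $\saw{2R}-\saw{2R-c}$ is $c$ or $c-1$. The function $h$ jumps up at $-a$, and jumps down by $\frac1k$ at each corner of $\sigma$. No such corner lies in $(-a,-b)$, so $h(Q)=\max h-\frac1{2k}$, and the last term is at most $\frac1k$. Finally we apply \eqref{square}. If $k=2$ then $[u,u]=-\frac14$. If $k=3$, the pair $(a,-b)$ contributes $-\frac19$. The third corner $x$ contributes at most $\frac19$ if $x<0$, and contributes $\frac13\sgn(x-a)-\frac19\sgn(x-b)\leq\frac29$ if $x>0$. In all cases $[u,u]+\frac1k\leq\frac49$. Together with \eqref{twist}, this gives
$$E(v)\leq\tfrac6{11}-1+\tfrac49<0,$$
contrary to Proposition \ref{energy}. Hence $t\neq1$, and Proposition \ref{disjoint} is proved.

\subsection{A Remark on the Hypotheses}
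\label{remark}

The condition $q\geq2$ cannot be dropped. Baker, Kegel and McCoy \cite{BKM} give twelve band moves from alternating links to the unknot for which $K$ has exactly one alternating surgery. The core of such a move is not a crossing arc in an alternating diagram, since an alternating diagram of $T$ would give $K$ a whole interval of alternating surgeries.

We have also assumed throughout that the surgery on $K$ covers a tangle replacement on $L$. This is what provides the arc $\alpha$ and a Seifert surface disjoint from the branch set. The conjecture of \cite{BKM} for an arbitrary knot $K$ is not proved here. By Theorem \ref{tangle}, it is reduced to showing that every non-integral alternating surgery is equivariant for some strong inversion with alternating branch set.

\end{document}
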